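\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newcommand{\OM}{\Omega}
\newcommand{\disk}{\mathbb{D}}
\newcommand{\half}{\mathbb{H}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ol}{\overline}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{result}[thm]{Result}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Proper mappings of homogeneous and divisible domains]{Proper holomorphic mappings of\\ homogeneous and divisible domains in $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

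\begin{abstract}
We determine all proper holomorphic maps between equidimensional bounded domains that are homogeneous or have a compact quotient manifold, and between equidimensional Siegel domains over arbitrary convex cones. In particular, Alexander's theorem holds for such a domain if and only if the disk is not a direct factor of it. Under the same condition, every proper holomorphic map of the domain onto a normal complex space is the quotient by a finite group of automorphisms. No boundary regularity is assumed, either of the domains or of the maps.
\end{abstract}
\maketitle

\section{Introduction}

This paper is devoted to the following theorem.

\begin{thm}\label{THM:MAIN}
Let $\OM,\OM'\subset\C^n$ be domains, and assume that either
\begin{itemize}
\item[$(a)$] each of them is a bounded domain that is homogeneous or divisible, or
\item[$(b)$] both are Siegel domains.
\end{itemize}
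Let $F:\OM\to\OM'$ be a proper holomorphic map. Then $\OM$ and $\OM'$ can be identified biholomorphically with a product $\disk^s\times Y$, $s\geq0$, in such a way that
\[
F(\zeta_1,\dots,\zeta_s,y)=(B_1(\zeta_1),\dots,B_s(\zeta_s),y),
\]
where the $B_l$ are finite Blaschke products. In particular, all proper holomorphic self-maps of $\OM$ are automorphisms if and only if $\OM$ has no disk factor.
\end{thm}

Here a bounded domain is \emph{divisible} if a discrete group of automorphisms acts freely on it with compact quotient. A domain \emph{has a disk factor} if it is biholomorphic to $\disk\times Y$ for some complex manifold $Y$, possibly a point. Siegel domains are defined in Section~\ref{SEC:GEOM}; they include the tubes over all open convex cones containing no line.
\smallskip

Alexander \cite{Al} proved that the proper holomorphic self-maps of the ball in $\C^n$, $n>1$, are automorphisms. Which other domains with a large automorphism group share this property? For symmetric domains the answer is known, through the work of Tumanov and Khenkin \cite{TK1,TK2}, Henkin and Novikov \cite{HN} and Tu \cite{Tu}. The following statement unifies their conclusions; see Seo \cite{Seo} for reducible domains.

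\begin{result}[Bharali and Janardhanan \cite{BJ}]
A proper holomorphic map between two bounded symmetric domains in $\C^n$, $n>1$, at least one of which is irreducible, is biholomorphic.
\end{result}

Beyond symmetric domains, the best result known to us concerns the \emph{nondegenerate} Siegel domains of the second kind, those whose Hermitian form has linearly independent components.

\begin{result}[Tumanov \cite{Tum}; see also \cite{Fo}]\label{RES:TUM}
A proper holomorphic map between nondegenerate Siegel domains of the second kind in $\C^n$ is biholomorphic and rational.
\end{result}

Result~\ref{RES:TUM} rests on the CR rigidity of the Shilov boundary. This rigidity is absent in the degenerate case: for a tube, the Shilov boundary is just $\R^n$. Thus the two results leave out non-symmetric homogeneous domains as simple as the tube in $\C^5$ over Vinberg's cone. They also leave out the non-symmetric divisible domains, such as the universal covers of Kodaira fibrations. Theorem~\ref{THM:MAIN} answers the question for both classes. Its proof works for multivalued maps too (see Definition~\ref{DEF:CORR}), and gives:

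\begin{thm}\label{THM:CORR}
Let $\OM$ and $\OM'$ be as in Theorem~\ref{THM:MAIN}, and assume that $\OM$ has no disk factor.
\begin{itemize}
\item[$(i)$] Every irreducible proper correspondence between $\OM$ and $\OM'$ is the graph of a biholomorphism.
\item[$(ii)$] Every proper holomorphic map of $\OM$ onto a normal complex space $Y$ induces an isomorphism $\OM/G\to Y$ for some finite group $G\subset\Aut(\OM)$.
\end{itemize}
\end{thm}

Part $(ii)$ extends the factorization theorems of Rudin \cite{Ru} for the ball, and of Meschiari \cite{Me} and Mok, Ng and Tu \cite{MNT} for irreducible symmetric domains.
\smallskip

Our strategy bears some resemblance to Janardhanan's proof \cite{Ja} of Alexander's theorem for a class of smooth balanced domains of finite type. There, the symmetry of the domain forces the branch locus to be a cone, which brings the problem to the vertex. Recurrence is then played against a discrete invariant, the order of vanishing of the Levi determinant. That invariant makes no sense on our boundaries, but both halves of the scheme have loose analogues here. For divisible domains we use recurrence modulo $\Aut(\OM)$, and the discrete invariant is a connected component of $\Aut(\OM)$. For Siegel domains the vertex is a point of the Shilov boundary, and the orbits of the dilations carry information from it to the whole domain. This yields the following local statement, known for classical and for nondegenerate domains from \cite{TK1,TK2}.

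\begin{prop}\label{PROP:LOCAL}
Let $D,D'\subset\C^n$ be Siegel domains, and assume that $D$ has no disk factor. Let $\phi:U\to U'$ be a biholomorphism between open sets of $\C^n$ with $\phi(U\cap D)=U'\cap D'$, and let $p\in U$ lie in the Shilov boundary of $D$. Then $\phi$ agrees near $p$ with a birational map that sends $D$ biholomorphically onto $D'$.
\end{prop}

In outline, Theorem~\ref{THM:MAIN} is proved as follows.
\begin{itemize}
\item The Bergman kernel of a Siegel domain extends past the boundary. By Bell's method \cite{Be}, $F$ extends biholomorphically across some point of the Shilov boundary.
\item Apart from the contribution of disk factors, the holomorphic vector fields tangent to the boundary near this point are polynomial. So $F$ carries the generator of the dilations to a global field, and Proposition~\ref{PROP:LOCAL} follows. This settles $(b)$.
\item In case $(a)$, we renormalize $F$ by automorphisms along a random walk. All the limit maps are biholomorphic, and the biholomorphisms that approximate $F$ eventually stay in one connected component.
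\item It follows that $F$ is the product of a biholomorphism and a proper map of a homogeneous factor, to which $(b)$ applies.
\end{itemize}

Section~\ref{SEC:GEOM} treats the tangent vector fields, and Section~\ref{SEC:DYN} the random walk. Section~\ref{SEC:PROPS} contains three propositions on which the proofs, given in Section~\ref{SEC:PROOFS}, depend. Throughout, $Jf=\det df$, $\half$ is the upper half-plane, $d_\OM$ is the Kobayashi distance, and $G^0$ is the identity component of a Lie group $G$.

\section{Boundary geometry of Siegel domains}\label{SEC:GEOM}

\begin{defn}
Let $V\subset\R^k$ be an open convex cone containing no line. Let $H:\C^m\times\C^m\to\C^k$, $m\geq0$, be Hermitian and linear in its first argument, with $H(w,w)\in\ol V\setminus\{0\}$ for $w\neq0$. Put $\rho(z,w)=\im z-H(w,w)$. The associated \emph{Siegel domain} is $D=\rho^{-1}(V)\subset\C^k\times\C^m$, and its \emph{Shilov boundary} is $\Sigma=\rho^{-1}(0)$.
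\end{defn}

\begin{result}[Vinberg, Gindikin and Piatetski-Shapiro \cite{VGP}]\label{RES:VGP}
Every bounded homogeneous domain is biholomorphic to a Siegel domain.
\end{result}

The domain $D$ is convex. It is preserved by the dilations $S_t(z,w)=(t^2z,tw)$, $t>0$, whose generator is $E=(2z,w)$. It is also preserved by the \emph{Heisenberg translations}
\[
(z,w)\mapsto(z+x+2iH(w,c)+iH(c,c),\,w+c),\qquad x\in\R^k,\ c\in\C^m,
\]
which preserve $\rho$ and act transitively on $\Sigma$. Their generators are $(x+2iH(w,c),c)$. Combining those for $c$ and $ic$, we see that the complex span of the generators contains all constant vector fields.

Let $V^*$ be the closed dual cone, and choose a basis $\xi_1,\dots,\xi_k$ of $\R^k$ in its interior. On $\ol D$ we have $|w|^2\leq C\im\pair{\xi_l}{z}$. Hence the functions
\begin{equation}\label{EQ:BDD}
\sigma_l=(\pair{\xi_l}{z}+i)^{-1}\quad(1\leq l\leq k)\qquad\text{and}\qquad\sigma_1w
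\end{equation}
map $D$ biholomorphically onto a bounded domain. The product $\sigma=\sigma_1\cdots\sigma_k$ satisfies $0<|\sigma|\leq1$ on $\ol D$, and $\ol D\cap\{|\sigma|\geq c\}$ is compact for $c>0$.

After a linear change of coordinates, $V=(0,\infty)^r\times V_0$, where $V_0\subset\R^{k-r}$ has no half-line as a direct factor. Among the components $H_1,\dots,H_r$, let those that vanish identically be $H_1,\dots,H_s$. Then
\begin{equation}\label{EQ:SPLIT}
D=\half^s\times D_0,
\end{equation}
where $D_0$ is a point or a Siegel domain with $s=0$. We fix such coordinates. Clearly $s=0$ if $D$ has no disk factor. Objects attached to a second domain $D'$ will carry a prime.

\begin{defn}
A vector field $X$ is \emph{tangent} to a closed convex set $C$ at $p\in C$ if both $X(p)$ and $-X(p)$ lie in the tangent cone of $C$ at $p$. We write $\mathfrak g(D)$ for the real vector space of germs at $0$ of holomorphic vector fields that are tangent to $\ol D$ at all points of $\ol D$ near $0$.
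\end{defn}

Tangent cones are preserved by local diffeomorphisms, so tangency is too. We shall use Nagumo's invariance principle: \emph{if a smooth vector field is tangent to $C$ at every point of $C$, then an integral curve that meets $C$ lies in $C$.} Indeed, if $p^*$ is the point of $C$ nearest to $p$, then $X(p^*)$ is orthogonal to $p-p^*$. Along an integral curve, the derivative of $|p-p^*|^2$ is therefore locally $O(|p-p^*|^2)$, and Gronwall's lemma applies.

Put
\begin{align*}
\mathcal P&=\{(\xi,y)\in V^*\times\ol V:\pair{\xi}{y}=0\},\\
\mathfrak a&=\{A\in{\rm End}(\C^k):\pair{\xi}{Ay}=0\text{ for all }(\xi,y)\in\mathcal P\}.
\end{align*}
The tangent cone of $\ol V$ at $y$ is defined by the inequalities $\pair{\xi}{\cdot}\geq0$ with $(\xi,y)\in\mathcal P$. In the coordinates $(x,y,w)$ given by $z=x+iy+iH(w,w)$, we have $\ol D=\R^k\times\ol V\times\C^m$. So the tangency of a field $X=(a,b)$ is expressed by
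\begin{equation}\label{EQ:TAN}
\pair{\xi}{Q(x,y,w)}=0\ \text{ for }(\xi,y)\in\mathcal P,\qquad Q:=\im a-2\re H(b,w).
\end{equation}

The first half of the next proof is the classical rank-one criterion for a linear Lie algebra to be of finite type; cf.\ \cite{GQS}.

\begin{lemma}\label{LEM:CONE}
There is an integer $N_0$ such that every polynomial map $P:\C^k\to\C^k$ with $dP(x)\in\mathfrak a$ for all $x\in\R^k$ has the form
\[
P(z)=(P_1(z_1),\dots,P_r(z_r),P_0(z_{r+1},\dots,z_k)),\qquad\deg P_0\leq N_0.
\]
\end{lemma}

\begin{proof}
Taking $\xi$ and $y$ in different factors of the cone shows that the elements of $\mathfrak a$ are block diagonal. We may thus assume that $V=V_0$, and we must show that the space $\mathcal S$ of all such $P$ is finite-dimensional. Suppose it is not.

The space $\mathcal S$ is graded and stable under differentiation. Let $\C[\partial]$ be the ring of constant-coefficient differential operators, and pair $(T_1,\dots,T_k)\in\C[\partial]^k$ with $P$ by $\sum(T_lP_l)(0)$. The annihilator $\mathcal S^\perp$ is a graded submodule, and $\C[\partial]^k/\mathcal S^\perp$ is infinite-dimensional. Its support therefore contains a point $\lambda\neq0$. This means that there is $\alpha\in\C^k\setminus\{0\}$ with $\sum\alpha_lT_l(\lambda)=0$ for all $T\in\mathcal S^\perp$. In degree one, this says that $A:z\mapsto\pair{\lambda}{z}\alpha$ belongs to $\mathcal S$. Hence
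\[
\pair{\xi}{\alpha}\pair{\lambda}{y}=0\quad\text{for all }(\xi,y)\in\mathcal P.
\]
The relation persists when $\alpha$ and $\lambda$ are replaced by their real or imaginary parts, so we may take both to be real and non-zero. By the invariance principle, $e^{tA}$ preserves $\ol V$ for all $t\in\R$.

If $\pair{\lambda}{\alpha}=0$, then $e^{tA}y=y+t\pair{\lambda}{y}\alpha$, and $\ol V$ contains a line, which is impossible. Otherwise we may assume that $\pair{\lambda}{\alpha}=1$. Then $A$ is a projection of rank one, and $e^{tA}=(I-A)+e^tA$. Letting $t\to\pm\infty$, we find that $A$ and $I-A$ both preserve $\ol V$. Thus $\ol V=A\ol V\oplus(I-A)\ol V$ has a half-line as a direct factor, contrary to the choice of $V_0$.
\end{proof}

Complete vector fields on $D$ are polynomial by \cite{KMO}, and so are the infinitesimal automorphisms of nondegenerate quadrics \cite{Bel,Tum}. The next lemma combines the usual computation on a quadric with Lemma~\ref{LEM:CONE}.

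\begin{lemma}\label{LEM:FIELDS}
There is an integer $N$ with the following property. For every $X\in\mathfrak g(D)$ and $l\leq s$, the $z_l$-component of $X$ depends on $z_l$ alone, and all the remaining components of $X$ are polynomials of degree less than $N$. Moreover, a polynomial field in $\mathfrak g(D)$ is tangent to $\ol D$ at every point of $\ol D$.
\end{lemma}

\begin{proof}
Replace $(x,y,w)$ by $(t^2x,t^2y,tw)$ in \eqref{EQ:TAN} and expand in $t$. This shows that each weighted homogeneous part of $X$ satisfies \eqref{EQ:TAN} globally. The last assertion follows, and we may assume from now on that $X=(a,b)$ is polynomial.

Let $a^j,b^j$ be the parts of $a,b$ of degree $j$ in $w$, regarded as functions of $(x,w)\in\R^k\times\C^m$. Put
\begin{gather*}
\beta=H(w,b^0),\qquad\kappa=H(b^1,w),\qquad\gamma=H(b^2,w),\\
\Delta=\sum_lH_l(w,w)\frac{\partial}{\partial x_l},\qquad\nabla=\Delta+\sum_ly_l\frac{\partial}{\partial x_l}.
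\end{gather*}
By polarization, a holomorphic polynomial $c(w)$ with $H(c(w),w)\equiv0$ is zero. Thus bounds on the degrees of $\beta,\kappa,\gamma$ in $x$ give bounds on those of $b^0,b^1,b^2$.

Substituting $x+iy+iH(w,w)$ for $x$ amounts to applying $e^{i\nabla}$. When $w$ is replaced by $e^{i\vartheta}w$, the coefficient $Q_j$ of $e^{ij\vartheta}$ in $Q$ is therefore
\begin{align*}
Q_0&=\im(e^{i\nabla}a^0)-2\re(e^{i\nabla}\kappa),\\
Q_1&=e^{i\nabla}\big(\tfrac1{2i}a^1-\gamma\big)-e^{-i\nabla}\beta,\\
Q_j&=e^{i\nabla}\big(\tfrac1{2i}a^j-H(b^{j+1},w)\big),\qquad j\geq2.
\end{align*}
Consider the part of $Q_j$ of a given degree in $(w,\ol w)$. By \eqref{EQ:TAN}, it vanishes at $y=0$, and its term linear in $y$ is given by a matrix in $\mathfrak a$.

For $j\geq2$, degrees $j$ and $j+2$ at $y=0$ give $a^j=0$ and $b^{j+1}=0$.

For $j=1$, degrees $1$, $3$ and $5$ at $y=0$ give
\[
a^1=2i\beta,\qquad\gamma=2i\Delta\beta,\qquad\Delta\gamma=0.
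\]
Hence $\Delta^2\beta=0$. The term of degree $1$ that is linear in $y$ gives $d_x\beta\in\mathfrak a$, so Lemma~\ref{LEM:CONE} applies to $\beta(\cdot,w)$. For $l\leq r$ we obtain $H_l(w,w)^2\,\partial^2\beta_l/\partial x_l^2=0$. Since $\beta_l=0$ when $H_l=0$, each such $\beta_l$ is affine in $x$. So $b^0$, $a^1$ and $b^2$ have bounded degree.

For $j=0$, degree $0$ shows that $a^0$ is real and that $da^0\in\mathfrak a$. Consequently
\[
Q_0=(\sin\nabla)\,a^0-2(\cos\nabla)\re\kappa+2(\sin\nabla)\im\kappa.
\]
Degrees $2$, $4$ and $6$ at $y=0$ give
\[
2\re\kappa=\Delta a^0,\qquad\Delta\im\kappa=0,\qquad6\Delta^2\re\kappa=\Delta^3a^0.
\]
Hence $\Delta^3a^0=0$. The term of degree $2$ that is linear in $y$ gives $d_x\im\kappa\in\mathfrak a$. Apply Lemma~\ref{LEM:CONE} to $a^0$ and to $\im\kappa(\cdot,w)$. For $s<l\leq r$, we find that $a^0_l$ has degree at most $2$ and that $\im\kappa_l$ is independent of $x$. For $l\leq s$, we have $\kappa_l=\beta_l=0$ and $a_l=a^0_l(z_l)$. Thus $\kappa$, and the components $a^0_l$ with $l>s$, have bounded degree.
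\end{proof}

\section{Dynamics of the automorphism group}\label{SEC:DYN}

Call a bounded domain $\OM$ \emph{cocompact} if $\OM/\Aut(\OM)$ is compact. Homogeneous and divisible domains are cocompact. On a cocompact domain, all closed Kobayashi balls of some fixed radius are compact. Hence $d_\OM$ is complete and $\OM$ is taut. We refer to \cite{Ko} for this and for two further facts. The automorphism group of a hyperbolic manifold is a Lie group that acts properly, and $\Aut(Y_1\times Y_2)^0=\Aut(Y_1)^0\times\Aut(Y_2)^0$ for hyperbolic $Y_1,Y_2$.

The recurrent sequence that we need is provided by a random walk, in the spirit of Furstenberg and of Lyons and Sullivan \cite{LS}.

\begin{lemma}\label{LEM:WALK}
Let $\OM$ be cocompact, and let $W\Subset U\Subset\OM$ be subdomains such that $\Aut(\OM)\cdot W=\OM$. Let $\mathcal F$ be a countable family of bounded holomorphic functions on $\OM$. Then there are a compact set $C$ with $W\subset C\subset U$, automorphisms $g_j$, and points $x_j\in W$, such that:
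\begin{itemize}
\item[$(i)$] the points $p_j=g_j(x_j)$ satisfy $p_{j+1}\in g_j(C)$;
\item[$(ii)$] for each $u\in\mathcal F$, the sequence $u\circ g_j$ converges locally uniformly to a constant, which is non-zero unless $u\equiv0$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $C\subset U$ be a closed Euclidean $\varepsilon$-neighbourhood of $\ol W$. Fix a sequence of automorphisms under which the images of $W$ cover $\OM$. Let $\eta_0,\eta_1,\dots$ be independent and uniformly distributed in the ball of radius $\varepsilon$ about $0$, and pick $p_0\in\OM$. Given $p_j$, let $g_j$ be the first automorphism in the fixed sequence with $p_j\in g_j(W)$, and set
\[
x_j=g_j^{-1}(p_j),\qquad p_{j+1}=g_j(x_j+\eta_j).
\]
Then $(i)$ holds.

Let $u\in\mathcal F$, $u\not\equiv0$. By the mean value property, $u(p_j)$ is a bounded martingale. Since $\log|u|$ is plurisubharmonic and locally integrable, $\log|u(p_j)|$, $j\geq1$, is an integrable submartingale, and it is bounded above. So $u(p_j)$ converges almost surely to some $c\neq0$. Martingale increments are orthogonal, so $\sum_j\mathbb E|u(p_{j+1})-u(p_j)|^2<\infty$. Hence, almost surely,
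\[
\int_{|x-x_j|<\varepsilon}|u(g_j(x))-u(p_j)|^2\longrightarrow0.
\]
Every limit function of the bounded sequence $u\circ g_j$ then equals $c$ on a ball, and so on all of $\OM$. As $\mathcal F$ is countable, $(ii)$ holds almost surely.
\end{proof}

Our discrete invariant comes from the following splitting theorem.

\begin{result}[Nadel \cite{Na}, Frankel \cite{Fr}]\label{RES:FRANKEL}
The universal cover of a compact complex manifold with ample canonical bundle is biholomorphic to $B_1\times M_1$, where $B_1$ is a bounded symmetric domain and $\Aut(M_1)$ is discrete. Either factor may be a point.
\end{result}

\begin{lemma}\label{LEM:PROD}
Let $\OM$ be a bounded domain that is homogeneous or divisible. Then $\OM\cong B\times M$, where $B$ is a Siegel domain or a point, and the orbits of $\Aut(\OM)^0$ are the fibres of the projection $\pi:\OM\to M$. The group $\Aut(M)$ is countable, and there is a homomorphism $\theta:\Aut(\OM)\to\Aut(M)$, trivial on $\Aut(\OM)^0$, with $\pi\circ g=\theta(g)\circ\pi$.
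\end{lemma}

\begin{proof}
The last sentence follows from the preceding one, since $\Aut(\OM)^0$ is a normal subgroup of countable index. If $\OM$ is homogeneous, take $M$ to be a point and use Result~\ref{RES:VGP}.

Let $\OM$ be divisible. The canonical bundle of a compact quotient is positive, thanks to the Bergman kernel. So the universal cover $\widetilde\OM$ splits as in Result~\ref{RES:FRANKEL}, and $G:=\Aut(\widetilde\OM)^0=\Aut(B_1)^0$. Let $\Pi$ be the fundamental group of the quotient, and let $\Lambda$ be its normal subgroup $\pi_1(\OM)$. Let $L$ be the identity component of the centralizer of $\Lambda$ in $G$. The one-parameter subgroups of $L$ are exactly the lifts of those of $\Aut(\OM)$.

The group $\Pi$ is a cocompact lattice in $\Aut(\widetilde\OM)$, so $\Pi\cap G$ is a cocompact lattice in the open subgroup $G$. It normalizes $L$. By the Borel density theorem, $L$ is normal in $G$. Therefore $\widetilde\OM=B\times Y$, where $B$ is symmetric or a point, and $L=\Aut(B)^0$.

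An element of $\Lambda$ commutes with the symmetry at each $b\in B$, and so preserves its fixed set $\{b\}\times Y$. Since it commutes with all of $L$, it acts in the same way on each of these sets. Thus $\OM=B\times(Y/\Lambda)$, as required.
\end{proof}

\section{Three auxiliary propositions}\label{SEC:PROPS}

In this section, $\OM,\OM'\subset\C^n$ are biholomorphic to bounded domains.

\begin{defn}\label{DEF:CORR}
A \emph{proper correspondence} between $\OM$ and $\OM'$ is a non-empty closed analytic set $\mathcal X\subset\OM\times\OM'$ of pure dimension $n$ whose two projections are proper.
\end{defn}

The graph of a proper holomorphic map is an irreducible proper correspondence. In general, both projections are finite branched coverings. Off thin sets, $\mathcal X$ is thus given locally by \emph{branches} $f_1,\dots,f_\mu$ from $\OM$ to $\OM'$, and by \emph{inverse branches} $\check f_1,\dots,\check f_{\mu'}$. No $Jf_i$ vanishes identically. Bounded symmetric expressions in the branches extend holomorphically to $\OM$.

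Choose a bounded holomorphic function $\chi$ on $\OM'$ that takes $\mu$ distinct values on some fibre, and put
\[
R(p,T)=\prod_i\big(T-\chi(f_i(p))\big).
\]
The coefficients of $R$ and its discriminant $\delta\not\equiv0$ are bounded holomorphic functions on $\OM$. The covering $\mathcal X\to\OM$ is unbranched where $\delta\neq0$. Define $R'$ and $\delta'$ on $\OM'$ in the same way.

By the change of variables formula and the $L^2$ removable singularity theorem, $Ah=\sum_iJf_i\cdot h\circ f_i$ defines a bounded operator $A:A^2(\OM')\to A^2(\OM)$ between the Bergman spaces. Its adjoint is the analogous operator built from the inverse branches, since the two pairings are the same integral over $\mathcal X$. This gives the transformation rule of Bell \cite{Be} and Bedford and Bell \cite{BB} for the Bergman kernels: when $\delta(p)\delta'(q)\neq0$,
\begin{equation}\label{EQ:BELL}
\sum_iJf_i(p)\,K_{\OM'}(f_i(p),q)=\sum_iK_\OM(p,\check f_i(q))\,\ol{J\check f_i(q)}.
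\end{equation}

\begin{prop}\label{PROP:EXT}
Let $\mathcal X$ be a proper correspondence between Siegel domains $D$ and $D'$. Then there is a biholomorphism $\phi:U\to U'$, where $U$ is a neighbourhood of a point of $\Sigma$, such that $\phi(U\cap D)=U'\cap D'$ and the graph of $\phi|_{U\cap D}$ lies in $\mathcal X$.
\end{prop}

\begin{proof}
Fix $e\in V\times\{0\}$. Let $p,q\in D$, and let $t>0$ be such that $q-ite\in D$. The function $\zeta\mapsto K_D(p+\zeta e,q+\ol\zeta e)$ is holomorphic near the strip $0\leq\im\zeta\leq t$, and is constant on $\R$. Hence
\begin{equation}\label{EQ:SHIFT}
K_D(p,q)=K_D(p+ite,q-ite).
\end{equation}
So $K_D(\cdot,q)$ extends holomorphically to the neighbourhood $D-ite$ of $\ol D$. It is also bounded on $\ol D$. Indeed, for $p\in\ol D$, the point $p+ite$ is the image of $ite$ under an affine map of Jacobian $1$ that sends $D$ into $D$. Thus $|h(p+ite)|\leq C_t\|h\|$ for all $h\in A^2(D)$.

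The same holds on $D'$. Let $\mathcal H$ be the span of the functions $K_{D'}(\cdot,q)$ with $\delta'(q)\neq0$. Each $h\in\mathcal H$ is holomorphic near $\ol{D'}$ and bounded on $\ol{D'}$. By \eqref{EQ:BELL}, $Ah$ is holomorphic near $\ol D$ and bounded on $\ol D$.
\smallskip

\noindent{\bf Claim:} \emph{The $1$-jets of an element of $\mathcal H$ can be prescribed at any finite set of points of $\ol{D'}$.}

Suppose that a linear functional of these jets annihilates $\mathcal H$. By \eqref{EQ:SHIFT}, we have $K_{D'}(\cdot,q+ie')=K_{D'}(\cdot+ie',q)$. So the translate of the functional by $ie'$, which is supported in $D'$, annihilates $K_{D'}(\cdot,q)$ for a dense set of $q$. It therefore annihilates $A^2(D')$. Since $D'$ is biholomorphic to a bounded domain, the functional is zero. This proves the claim.
\smallskip

Choose $h_1,\dots,h_\mu\in\mathcal H$ with $\Theta:=\det(h_l\circ f_i)^2\not\equiv0$. Cramer's rule, applied to the system $\sum_iJf_i\cdot h_l\circ f_i=Ah_l$, shows that each $\Theta\,Jf_i$ is bounded. So
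\[
u=\Theta\cdot\prod_i(\Theta\,Jf_i)\cdot\prod_i\sigma'\circ f_i
\]
is a product of bounded factors. It is holomorphic on $D$ and not identically zero.

If $u$ tended to $0$ at every point of $\Sigma$, then by Schwarz reflection it would vanish on each half-plane $p+\half e$, $p\in\Sigma$. It would then vanish on $\Sigma+ie$, which contains a translate of $\R^k$ in each slice $\{w={\rm const}\}$, and hence on $D$. There are therefore points $a_j\in D$ with $a_j\to p\in\Sigma$, $\delta(a_j)\neq0$ and $\inf|u(a_j)|>0$. Every factor of $u$ is bounded away from zero along this sequence. After passing to a subsequence,
\[
f_i(a_j)\to q_i\in\ol{D'},\qquad Jf_i(a_j)\to c_i\neq0,
\]
and the $q_i$ are distinct.

By the claim, we can choose $\tilde h_1,\dots,\tilde h_{\mu(n+1)}\in\mathcal H$ so that the map
\[
\Psi:(t_i,v_i)_{i\leq\mu}\longmapsto\Big(\sum_it_i\,\tilde h_l(v_i)\Big)_{l\leq\mu(n+1)}
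\]
is biholomorphic near $(c_i,q_i)_i$. Then $\Psi^{-1}\circ(A\tilde h_l)_l$ is holomorphic on a ball $U$ about $p$, and equals $(Jf_i,f_i)_i$ near $a_j$ for large $j$. Let $\phi$ be its component corresponding to $f_1$. As $J\phi(p)=c_1\neq0$, we may assume that $\phi$ is injective on $U$.

The set of points of $U\cap D$ near which the graph of $\phi$ lies in $\mathcal X$ is open and non-empty. It is closed in $U\cap D$, by the properness of $\mathcal X\to D$ and the identity theorem. So it is all of the convex set $U\cap D$. In particular, $\phi(U\cap D)\subset D'$. The same argument applies to $\phi^{-1}$ on a ball $U'\subset\phi(U)$ about $\phi(p)$. It remains to replace $U$ by $\phi^{-1}(U')$.
\end{proof}

\begin{prop}\label{PROP:SPLIT}
Let $D,D'\subset\C^n$ be Siegel domains. Let $\phi:U\to U'$ be a biholomorphism with $\phi(U\cap D)=U'\cap D'$, and let $p\in U\cap\Sigma$. Then $\phi(p)\in\Sigma'$ and $s=s'$, and near $p$ the map $\phi$ is a product with respect to the decompositions \eqref{EQ:SPLIT}.
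\end{prop}

\begin{proof}
The set $\Sigma$ consists of the points of $\ol D$ through which there is no non-constant holomorphic disk in $\ol D$. Indeed, if $\rho(z,w)=y\neq0$, then $\zeta\mapsto(z+\zeta y,w)$ is such a disk. Conversely, on a disk through $0$, the non-negative harmonic functions $\im\pair{\xi_l}{z}$ vanish, and hence so do $z$ and $w$. It follows that $\phi(p)\in\Sigma'$. Heisenberg translations respect \eqref{EQ:SPLIT}, so we may assume that $p=0$ and $\phi(0)=0$. Then $\phi_*\mathfrak g(D)=\mathfrak g(D')$.

Take $N$ as in Lemma~\ref{LEM:FIELDS} for both domains. Let $\mathfrak h\subset\mathfrak g(D)$ consist of the fields that vanish to order at least $N$ at $0$, so that $\phi_*\mathfrak h=\mathfrak h'$. Write $\partial_l=\partial/\partial z_l$. By the lemma, every element of $\mathfrak h$ has the form $\sum_{l\leq s}a_l(z_l)\partial_l$. By \eqref{EQ:TAN}, $\mathfrak h$ contains $z_l^j\partial_l$ for $l\leq s$ and $j\geq N$. Pushing these fields forward, we see that the $D_0'$-component of $\phi$ is independent of $z_1,\dots,z_s$. Hence $s\leq s'$, and by symmetry $s=s'$.

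Let $X$ generate Heisenberg translations of $D_0$. It commutes with $\mathfrak h$, so $\phi_*X$ commutes with $\mathfrak h'$. For $l\leq s$, the component $a_l(z_l)$ of $\phi_*X$ thus satisfies $z_l\,\partial_la_l=ja_l$ for both $j=N$ and $j=N+1$. So $a_l=0$, that is, $X\phi_l=0$. Therefore $\phi_1,\dots,\phi_s$ are independent of the variables of $D_0$.
\end{proof}

\begin{prop}\label{PROP:LIMIT}
Let $\mathcal X$ be a proper correspondence between cocompact bounded domains $\OM$ and $\OM'$. There is a finite family $\mathcal F_0$ for which the following holds whenever Lemma~\ref{LEM:WALK} is applied with $\mathcal F\supset\mathcal F_0$. For large $j$, there are branches $\phi_j$ of $\mathcal X$ on $g_j(U)$, with $\phi_{j+1}=\phi_j$ near $p_{j+1}$, and biholomorphisms $\Gamma_j:\OM\to\OM'$, such that
\[
\sup_{p\in g_j(U)}d_{\OM'}(\phi_j(p),\Gamma_j(p))\longrightarrow0.
\]
In particular, $\OM$ and $\OM'$ are biholomorphic.
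\end{prop}

\begin{proof}
Let $\mathcal V$ consist of $\delta'$ and the coefficients of $R'$. Let $\mathcal F_0$ consist of $\delta$, the coefficients of $R$, and the elementary symmetric functions of $v\circ f_1,\dots,v\circ f_\mu$ for $v\in\mathcal V$. Note that $\prod_i\delta'\circ f_i\not\equiv0$.

The polynomials $R(g_j(\cdot),T)$ converge locally uniformly to a polynomial with constant coefficients and simple roots. Thus, given a subdomain $U_1\Subset\OM$, the branches of $\mathcal X$ are single-valued on $g_j(U_1)$ for large $j$: each is labelled by the root nearest to $\chi\circ f_i$. Since $p_{j+1}\in g_j(U)\cap g_{j+1}(U)$, we can choose the $\phi_j$ inductively. Choose $g_j'\in\Aut(\OM')$ so that the maps
\[
F_j=(g_j')^{-1}\circ\phi_j\circ g_j
\]
send $x_j$ into a fixed compact subset of $\OM'$. These maps continue to any given subdomain $U_1\Subset\OM$ containing $U$, once $j$ is large. It suffices to show that every subsequence of $\{F_j\}$ has a further subsequence converging locally uniformly on $\OM$ to a biholomorphism onto $\OM'$. For then there are biholomorphisms $\gamma_j$ with $\sup_Ud_{\OM'}(F_j,\gamma_j)\to0$, and we take $\Gamma_j=g_j'\circ\gamma_j\circ g_j^{-1}$.

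By tautness and Montel's theorem, we may assume that $x_j\to x\in\OM$, that $F_j\to F_\infty:\OM\to\OM'$, and that $v\circ g_j'\to v_\infty$ for each $v\in\mathcal V$. By the choice of $\mathcal F_0$, the function $v_\infty\circ F_\infty$ is a root of a monic polynomial with constant coefficients. It is therefore constant, and for $v=\delta'$ the constant is not zero.

Hence there is a ball $O$ about $F_\infty(x)$ on which $\delta'\circ g_j'$ has no zeros for large $j$. The inverse branches of $\mathcal X$ then give maps $\psi_j:O\to\OM$ such that $\psi_j$ is inverse to $F_j$ near $x_j$. By tautness, a subsequence converges to a map $\psi:O\to\OM$, and $F_\infty\circ\psi={\rm id}$. Thus each $v_\infty$ is constant on $O$, and hence on $\OM'$.

So $R'(g_j'(\cdot),T)$ also converges to a polynomial with constant coefficients and simple roots. As before, the $\psi_j$ continue to larger and larger subdomains of $\OM'$, and $\psi$ extends to a holomorphic map $\OM'\to\OM$. By the identity theorem, it is the inverse of $F_\infty$.
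\end{proof}

\section{Proofs of Proposition~\ref{PROP:LOCAL} and Theorems~\ref{THM:MAIN} and~\ref{THM:CORR}}\label{SEC:PROOFS}

\begin{proof}[The proof of Proposition~\ref{PROP:LOCAL}]
Of the hypothesis on $D$, we shall use only that $s=0$. By Proposition~\ref{PROP:SPLIT}, we have $s'=0$, and we may assume that $p=0$ and $\phi(0)=0$. By Lemma~\ref{LEM:FIELDS}, the spaces $\mathfrak g(D)$ and $\mathfrak g(D')=\phi_*\mathfrak g(D)$ consist of polynomial fields.

Rationality now follows by a known device (see, for instance, \cite{IK}). The constant fields lie in the complex span of $\mathfrak g(D')$, so $P=(d\phi)^{-1}$ is a polynomial matrix. The pull-back $P\cdot(E'\circ\phi)$ of $E'$ is polynomial as well. As $E'$ is an invertible linear map, $\phi$ is rational, and is holomorphic off $Z=\{\det P=0\}$.

The field $X=\phi_*E$ is polynomial and is tangent to $\ol{D'}$ everywhere, and $d\phi\cdot E=X\circ\phi$ off $Z$. Since $Z$ has real codimension at least $2$, the cone $\bigcup_{t>0}S_t(Z)$ has measure zero. If $a\in D$ lies outside this cone, then $\tau\mapsto\phi(S_{e^\tau}a)$ is an integral curve of $X$, and it lies in $D'$ when $\tau$ is very negative. By the invariance principle, $\phi(a)\in\ol{D'}$. By continuity, $\phi(D\setminus Z)\subset\ol{D'}$.

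The compositions with $\phi$ of the bounded functions \eqref{EQ:BDD} for $D'$ therefore extend holomorphically to $D$. Each $\sigma_l'\circ\phi$ takes values in the disk $|\zeta+i/2|\leq1/2$, and so has no zeros, by the open mapping theorem. Thus $\phi$ is holomorphic on $D$. The identity $P\,d\phi=I$ shows that it is unbranched. Hence it is open, and $\phi(D)\subset D'$. The same reasoning applies to $\phi^{-1}$, and the two extensions are mutually inverse by the identity theorem.
\end{proof}

\begin{proof}[The proof of Theorems~\ref{THM:MAIN} and~\ref{THM:CORR}]
Let $\mathcal X$ be an irreducible proper correspondence between $\OM$ and $\OM'$. For Theorem~\ref{THM:MAIN}, it is the graph of $F$.
\medskip

\noindent{\bf Step 1.} \emph{Siegel domains.}
Let $\OM=D$ and $\OM'=D'$, and let $\phi$ be given by Proposition~\ref{PROP:EXT}. If $s=0$, the preceding proof extends $\phi$ to a biholomorphism $D\to D'$. Its graph shares an open piece with $\mathcal X$, and so equals $\mathcal X$. This proves Theorem~\ref{THM:CORR}$(i)$ in case $(b)$.

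Now let $s$ be arbitrary, and let $\mathcal X$ be the graph of $F$. By Proposition~\ref{PROP:SPLIT} and the identity theorem, $F$ is the product of maps $\half^s\to\half^s$ and $D_0\to D_0'$, and both must be proper. The second is biholomorphic, by what we have just proved. By the theorem of Remmert and Stein \cite{RS} (see also \cite[Theorem~7.3.3]{Ru0}), a proper self-map of $\disk^s$ is given, up to a permutation of the coordinates, by a finite Blaschke product in each variable. So $F$ has the form stated in Theorem~\ref{THM:MAIN}.
\medskip

\noindent{\bf Step 2.} \emph{In case $(a)$, the correspondence covers an automorphism of $M$.}
By Proposition~\ref{PROP:LIMIT} and Lemma~\ref{LEM:PROD}, we may assume that $\OM'=\OM\cong B\times M$. Identify $M$ with a slice $\{b_0\}\times M\subset\OM$. Then $\pi$ is a holomorphic retraction, and in particular a bounded $\C^n$-valued map. We claim that, for some $\alpha\in\Aut(M)$,
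\begin{equation}\label{EQ:FIBRE}
\pi(q)=\alpha(\pi(p))\quad\text{for all }(p,q)\in\mathcal X.
\end{equation}
Suppose not. Since $\mathcal X$ is irreducible, for each $\alpha$ there is a linear form $\lambda$ on $\C^n$ such that the bounded holomorphic function
\[
u_\alpha(p)=\prod_i\lambda\big(\pi(f_i(p))-\alpha(\pi(p))\big)
\]
is not identically zero. Add these countably many functions to $\mathcal F_0$, and apply Lemma~\ref{LEM:WALK} and Proposition~\ref{PROP:LIMIT}.

Choose $\eta>0$ so that the Kobayashi balls of radius $\eta$ about points of $C$ lie in $U$. The Kobayashi ball of radius $\eta$ about $p_{j+1}$ is connected and lies in $g_j(U)\cap g_{j+1}(U)$. So $\phi_j=\phi_{j+1}$ on it, and $d_\OM(\Gamma_j,\Gamma_{j+1})\to0$ uniformly on these balls. The automorphisms
\[
g_{j+1}^{-1}\circ\Gamma_j^{-1}\circ\Gamma_{j+1}\circ g_{j+1}
\]
thus move the points within distance $\eta$ of $x_{j+1}\in W$ by amounts tending to zero. By Montel's theorem and the identity theorem, they converge to the identity. They therefore lie in $\Aut(\OM)^0$ for large $j$. Hence $\theta(\Gamma_j)$ is eventually equal to a fixed $\alpha$, and
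\[
d_\OM\big(\pi(\phi_j(p_j)),\alpha(\pi(p_j))\big)\leq d_\OM\big(\phi_j(p_j),\Gamma_j(p_j)\big)\longrightarrow0.
\]
As $\OM$ is bounded, $d_\OM$ dominates a multiple of the Euclidean distance. So $u_\alpha(p_j)\to0$, which contradicts Lemma~\ref{LEM:WALK}$(ii)$. This proves \eqref{EQ:FIBRE}.
\medskip

\noindent{\bf Step 3.} \emph{The correspondence is a product.}
Composing with ${\rm id}\times\alpha^{-1}$, we may assume that $\alpha={\rm id}$. If $B$ is a point, we are done. Otherwise, write the branches as $(b,t)\mapsto(f_i(b,t),t)$ and the inverse branches as $(b',t)\mapsto(\check f_i(b',t),t)$, with $t\in M$. Suppose that neither $\delta(\cdot,t)$ nor $\delta'(\cdot,t)$ vanishes identically. Then the components of dimension $\dim B$ of the fibre of $\mathcal X$ over $t$ form a proper correspondence $\mathcal X_t$ of $B$ with itself, with branches $f_i(\cdot,t)$ and inverse branches $\check f_i(\cdot,t)$. By \eqref{EQ:BELL},
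\[
\sum_iJ_bf_i(b,t)\,K_B(f_i(b,t),b')=\sum_iK_B(b,\check f_i(b',t))\,\ol{J_{b'}\check f_i(b',t)}
\]
wherever $\delta(b,t)\delta'(b',t)\neq0$.

The left side is holomorphic in $t$ and the right side is antiholomorphic in $t$. So both are locally independent of $t$. Hence so is the functional $h\mapsto\sum_iJ_bf_i(b,t)\,h(f_i(b,t))$ on $A^2(B)$. Where the Jacobians do not vanish, this functional determines the set of points $f_i(b,t)$. The branches are therefore locally independent of $t$.

By irreducibility, $\mathcal X$ is the product of an irreducible component of some $\mathcal X_t$ with the diagonal of $M$. If $\mathcal X$ is the graph of a map, then so is this component. If $\OM$ has no disk factor, then neither does $B$. Step~1 now gives Theorem~\ref{THM:CORR}$(i)$ and the form of $F$ in case $(a)$. The last assertion of Theorem~\ref{THM:MAIN} follows, since $(\zeta,y)\mapsto(\zeta^2,y)$ is a non-injective proper self-map of $\disk\times Y$.
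\medskip

\noindent{\bf Step 4.} \emph{Factorization.}
Let $F:\OM\to Y$ be as in Theorem~\ref{THM:CORR}$(ii)$. Its fibres are compact analytic subsets of $\OM$, so $F$ is a finite branched covering. Let $p$ and $q$ lie in the same regular fibre. The irreducible component of $\OM\times_Y\OM$ through $(p,q)$ is a proper correspondence of $\OM$ with itself. By $(i)$, it is the graph of an automorphism. Thus $G=\{g\in\Aut(\OM):F\circ g=F\}$ acts transitively on every regular fibre. It also acts freely there, by the identity theorem, and so it is finite. The induced map $\OM/G\to Y$ is finite and bimeromorphic. Since $Y$ is normal, it is an isomorphism.
\end{proof}

\begin{rmk}
Proposition~\ref{PROP:LIMIT} shows that any two cocompact bounded domains in $\C^n$ related by a proper holomorphic map are biholomorphic. We do not know whether Theorem~\ref{THM:MAIN} itself holds for all cocompact domains.
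\end{rmk}

\end{document}
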